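\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bu}{\mathbf u}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The Erd\H{o}s--Rogers function for cliques of every size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Erd\H{o}s--Rogers function satisfies
$$f_{s,s+1}(n)=s^{1/2+o(1)}\sqrt{n\log n},$$
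uniformly for all $n\ge s$, where $o(1)\to0$ as $s\to\infty$. This improves both bounds in a recent theorem of Morris, Sahasrabudhe and Verstra\"ete. As a consequence, the $r$-colour vertex Folkman number of $K_s$ is $s^{1+o(1)}r^2\log r$. The upper bound rests on a graph with $s^{1+o(1)}$ vertices and clique number $s$ whose maximum cliques cannot all be hit by fewer than $s^{1-o(1)}$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

Let $f_s(n)=f_{s,s+1}(n)$ be the largest $k$ such that every $K_{s+1}$-free graph with $n$ vertices has a set of $k$ vertices spanning no copy of $K_s$. This function goes back to Erd\H{o}s and Rogers~\cite{ER}. For $s=2$ it is the inverse of the Ramsey number $R(3,k)$, and has order $\sqrt{n\log n}$ by the theorems of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} and Kim~\cite{Kim}. For $s\ge3$, a long sequence of constructions~\cite{BH,Kr,DR11,W,DRR,MV} led up to the theorem of Morris, Sahasrabudhe and Verstra\"ete~\cite{MSV} that
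\begin{equation}\label{eq:MSV}
c\sqrt{n\log n}\le f_s(n)\le Cs^3\sqrt{n\log n}
\end{equation}
for all $n\ge s^C$, where $c,C>0$ are absolute constants. They derived the lower bound from a result of Joret, Micek, Reed and Smid~\cite{JMRS}. They also outlined how to replace $s^3$ by $s^{3/2}\sqrt{\log s}$, identified $s\sqrt{\log s}$ as a barrier for constructions like theirs, and raised the problem of finding the true dependence on $s$.

Since then, OpenAI~\cite{OAI} has proved the conjecture of Ajtai, Erd\H{o}s, Koml\'os and Szemer\'edi~\cite{AEKS} that a $K_{s+1}$-free graph with $n$ vertices and average degree $d\ge2$ has an independent set of size $c_sn(\log d)/d$, and Kang (see~\cite[Section~1.1]{DDMNS}) has shown that one can take $c_s=\Omega(1/s)$. A union of $s-1$ independent sets is $K_s$-free, but the factor gained in this way is cancelled by $c_s$. As far as we know, it has remained open even whether the constant in the lower bound in~\eqref{eq:MSV} can be made to grow with $s$.

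We show that the correct exponent of $s$ is $1/2$, with no restriction on $n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C>0$ such that, for all $n\ge s\ge2$,
$$\frac{\sqrt{sn\log n}}{C(\log s)^3}\le f_s(n)\le e^{C(\log s)^{4/5}}\sqrt{sn\log n}.$$
\end{theorem}

The constructions in~\cite{DR11,W,DRR,MV,MSV} are assembled from complete $s$-partite graphs. In such a graph, deleting a $1/s$ fraction of the vertices destroys every copy of $K_s$, and this weakness is responsible for the barrier mentioned above. We use a different building block, in which one has to delete an $s^{-o(1)}$ fraction (Theorem~\ref{thm:block}). For the lower bound, we extend the variational method of~\cite{OAI} from edges to arbitrary families of cliques. We use the weighted triangle theorem of that preprint (Theorem~\ref{thm:OAI} below) as a black box.

\subsection{Vertex Folkman numbers}

Let $F(r,s)$ be the least order of a $K_{s+1}$-free graph that contains a monochromatic $K_s$ in every $r$-colouring of its vertices. Folkman~\cite{Fo} proved that these numbers are finite. For fixed $r$, Dudek and R\"odl~\cite{DR10} showed that $F(r,s)=O(s^2\log^4s)$, and H\`an, R\"odl and Szab\'o~\cite{HRS} improved this to $O(s^2\log^2s)$, which is the best bound that we know of. Theorem~\ref{thm:main} shows that the truth is almost linear in $s$.

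\begin{corollary}\label{cor:folkman}
There is an absolute constant $C>0$ such that, for all $r,s\ge2$,
$$\frac{sr^2\log r}{C(\log s)^6}\le F(r,s)\le e^{C(\log s)^{4/5}}sr^2\log r.$$
\end{corollary}

\subsection{Hitting all maximum cliques}

Bollob\'as, Erd\H{o}s and Tuza conjectured that if a graph with $N$ vertices has clique number $\Omega(N)$, then some $o(N)$ vertices meet all of its maximum cliques. (The conjecture is usually stated for independent sets; see~\cite{Alon}.) Alon~\cite{Alon} found examples that need $\Omega(\sqrt N)$ vertices, and no better ones seem to be known~\cite{CH}. Our building block shows that $N^{1-o(1)}$ vertices may be needed if the clique number is allowed to be $N^{1-o(1)}$. Throughout the paper, logarithms are natural and
$$\Lambda=\Lambda(s)=\exp\big((\log s)^{7/9}\big).$$

\begin{theorem}\label{thm:block}
For every sufficiently large $s$ there is a $K_{s+1}$-free graph $J$ such that
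\begin{itemize}
\item[$(a)$] $J-H$ contains a copy of $K_s$ for every set $H$ of at most $s/\Lambda$ vertices;
\item[$(b)$] $V(J)$ can be partitioned into at most $\Lambda$ cliques, so in particular $|V(J)|\le\Lambda s$.
\end{itemize}
\end{theorem}

For bounded $s$, the upper bound in Theorem~\ref{thm:main} follows from~\eqref{eq:MSV}. The lower bound follows from the independence bounds of~\cite{AKS,OAI}, since every neighbourhood in a $K_{s+1}$-free graph is $K_s$-free. In Sections~\ref{sec:block}--\ref{sec:rounding} we therefore assume that $s$ is sufficiently large. All implicit constants are absolute, and $o(1)$ tends to zero as $s\to\infty$, uniformly in $n$.

We prove Theorem~\ref{thm:block} in Section~\ref{sec:block}, and deduce the upper bound in Sections~\ref{sec:small} and~\ref{sec:large}, which treat small and large $n$ respectively. In Section~\ref{sec:two} we reduce the lower bound to two lemmas, which are proved in Sections~\ref{sec:optimal} and~\ref{sec:rounding}. Section~\ref{sec:final} contains the proof of Corollary~\ref{cor:folkman}.

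\section{The building block}\label{sec:block}

The idea behind Theorem~\ref{thm:block} is to superimpose many complete $s$-partite graphs, one for each value of a hidden vector $\bu$. The parts move around so much as $\bu$ varies that no small set contains a part of each of these graphs. Every vertex carries a little information about $\bu$. This is enough to decide whether two vertices lie in the same part, and to force all the vertices of a large clique to agree on a single $\bu$.

Several of the ingredients are borrowed. The use of squared distances comes from Behrend~\cite{Be}, and from the dense Ruzsa--Szemer\'edi graphs of Alon, Moitra and Sudakov~\cite{AMS}. Encoding consistent local views as a clique is due to Feige, Goldwasser, Lov\'asz, Safra and Szegedy~\cite{FGLSS}. The way in which we certify inner products is a Chinese remainder version of a protocol of Aaronson and Wigderson~\cite{AW}.

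\subsection{The parameters}

For a large integer $m$, set $q=2^{m^2}$ and $R=qm^3$, and define
$$U=[q]^{m^2},\qquad Y=\{y\in\Z^{m^2}:|y|\le R\},\qquad X=\{x\in\Z^{m^2}:|x|\le R+qm\},$$
where $|\cdot|$ is the Euclidean norm. Note that $U\subset Y$ and $Y+U\subset X$. Comparing with the volumes of the balls of radii $R(1+2/m^2)$ and $R(1-1/m^2)$ gives $|X|\le30|Y|$. We also have $2^{m^4}\le|Y|\le(2R+1)^{m^2}=2^{m^4}e^{O(m^2\log m)}$.

Let $\cP$ be the set of the first $480m^3$ primes, all of which are at most $m^4$. Set $t=\lceil\log_2(120m)\rceil$ and $\cR_0=\cP\times(\{0,1\}^{m^3})^t$. Given $s$, choose $m$ maximal such that $|\cR_0||Y|\le s$. Then
\begin{equation}\label{eq:s}
2^{m^4}\le s\le2^{m^4}e^{O(m^3\log m)},\qquad\text{and so}\qquad m^3\log m=o(\log\Lambda).
\end{equation}
Finally, let $\cR=\cR_0\times[E]$, where $E$ is chosen so that $2s\le|\cR||Y|\le4s$. By a \emph{ball} we mean a possibly empty set of the form $\{y\in Y:|y|^2\le\rho\}$ with $\rho\in\Z$.

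\begin{observation}
There are balls $Y_\kappa$, for $\kappa\in\cR$, such that $\sum_\kappa|Y_\kappa|=s$.
\end{observation}

\begin{proof}
Take $\lfloor s/|Y|\rfloor\le|\cR|/2$ of the balls to be $Y$. Every non-zero lattice point is at distance $1$ from a lattice point of smaller norm, so the sizes of consecutive non-empty balls differ by a factor of at most $2m^2+1$. The greedy algorithm therefore writes the remainder as a sum of $O(m^2\log|Y|)\le|\cR|/2$ sizes of balls. Let all other $Y_\kappa$ be empty.
\end{proof}

\subsection{The construction}

A \emph{slot} is a triple $\sigma=(\kappa,i,x)\in\cR\times[m]\times X$. Write $\kappa=(p,z_1,\dots,z_t,e)$. The \emph{queries} of $\sigma$ are the following $2m+t$ integer polynomials in the variable $\bu=(u_1,\dots,u_m)\in(\Z^{m^2})^m=\Z^{m^3}$:
$$\ip{u_j}{x}\ \text{ and }\ \ip{u_i}{u_j}\quad\text{for }j\in[m],\qquad\qquad\ip{\bu}{z_h}\quad\text{for }h\in[t].$$
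For each slot $\sigma$ and each $\bu\in U^m$ with $x-u_i\in Y_\kappa$, form the triple
$$v(\sigma,\bu)=\big(\sigma,\ \bu\bmod p,\ \text{the list of the values of the queries of $\sigma$ at $\bu$}\big).$$
These triples are the vertices of $J$; note that many different $\bu$ give the same vertex. We call $p$ the \emph{prime} of the vertex, $\bu\bmod p$ its \emph{residue}, and the listed values its \emph{answers}. An arbitrary vector $\bu\in\Z^{m^3}$ \emph{explains} the vertex if the values of the queries at $\bu$ equal the answers, and in this case it gives the vertex the \emph{name} $(\kappa,x-u_i)$.

Two vertices are adjacent in $J$ if all of the following hold.
\begin{itemize}
\item[$(i)$] Their slots are different.
\item[$(ii)$] If they have the same prime, then they have the same residue. Moreover, each answer of either vertex is congruent, modulo the prime of the other, to the value of the corresponding query at the residue of the other.
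\item[$(iii)$] No vector in $\Z^{m^3}$ explains both vertices and gives them the same name.
\end{itemize}

\begin{observation}\label{obs:names}
Every vector that explains a vertex gives it a name $(\kappa,y)$ with $y\in Y_\kappa$. If some vector explains two vertices and gives them different names, then they satisfy~$(iii)$.
\end{observation}

\begin{proof}
Let the slots be $(\kappa,i,x)$ and $(\kappa',i',x')$. On expanding the squares, we see that $|x-u_i|^2$ is determined by the slot and answers of the first vertex, and that $|(x-u_i)-(x'-u_{i'})|^2$ is determined by the slots and answers of the two vertices. Both claims follow.
\end{proof}

\begin{lemma}\label{lem:Jfree}
$J$ is $K_{s+1}$-free.
\end{lemma}

\begin{proof}
Suppose that $K$ is a clique with $|K|>s\ge|\cR||Y|/4$. Each $\kappa$ belongs to at most $30m|Y|$ slots, so by~$(i)$ more than a $1/(120m)$ fraction of the elements of $\cR$ appear in $K$. Hence more than $4m^2$ primes appear, and their product $\Pi$ exceeds $q^4$. Also, if $Z\subset\{0,1\}^{m^3}$ is the set of vectors that appear in $K$ as some $z_h$, then $(|Z|/2^{m^3})^t>1/(120m)\ge2^{-t}$, so $Z$ contains more than half of the cube.

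By~$(ii)$ and the Chinese remainder theorem, some $\bu\in\Z^{m^3}$ reduces to the residue of every vertex of $K$. By~$(ii)$ again, and since each vertex is consistent with its own residue, every answer of every vertex of $K$ is congruent modulo $\Pi$ to the value of its query at $\bu$.

For each coordinate, $Z$ contains two vectors that differ only in that coordinate. The corresponding coordinate of $\bu$ is therefore congruent modulo $\Pi$ to the difference of two answers, both of which lie in $[0,m^3q]$. So we may choose $\bu$ with $\|\bu\|_\infty\le m^3q$. Now all answers, and all values of queries at $\bu$, have absolute value at most $2m^8q^2<\Pi/2$, and hence the congruences are equalities. Thus $\bu$ explains every vertex of $K$. By~$(iii)$ it gives them distinct names, so $|K|\le\sum_\kappa|Y_\kappa|=s$ by Observation~\ref{obs:names}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:block}]
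By Lemma~\ref{lem:Jfree}, it remains to check $(a)$ and $(b)$. Let $|H|\le s/\Lambda$, and let $X_H\subset X$ be the set of points that appear in the slots of vertices of $H$. By~\eqref{eq:s}, we have $|X_H|<|U||Y|^{-1/m}$. If $u_1,\dots,u_m$ are independent uniform elements of $U$, then the expected number of $y\in Y$ such that $y+u_i\in X_H$ for all $i\in[m]$ is at most $|Y|(|X_H|/|U|)^m<1$. We can therefore fix $\bu\in U^m$ and indices $i(y)$ such that $y+u_{i(y)}\notin X_H$ for every $y\in Y$. The $s$ vertices
$$v\big((\kappa,i(y),y+u_{i(y)}),\bu\big),\qquad\kappa\in\cR,\quad y\in Y_\kappa,$$
avoid $H$. They are all obtained from $\bu$, which gives them distinct names, so they form a clique by Observation~\ref{obs:names}. This proves~$(a)$.

For~$(b)$, group together the vertices that have the same $\kappa$, the same $i$, the same residue and the same list of answers. Two vertices in a group have different values of $x$, and so satisfy $(i)$--$(iii)$. The number of groups is at most
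\[
|\cR|\cdot m\cdot(m^4)^{m^3}\cdot(2q^3+1)^{2m+t}=e^{O(m^3\log m)}\le\Lambda.\qedhere
\]
\end{proof}

\section{The construction when $n$ is small}\label{sec:small}

Set $D=\lceil\Lambda^3\log n\rceil$ in this section and the next. Since $\Lambda^5\le\exp((\log s)^{4/5})$, the upper bound in Theorem~\ref{thm:main} follows from Propositions~\ref{prop:small} and~\ref{prop:large}.

\begin{proposition}\label{prop:small}
If $n\ge s$ and $\log n\le s/\Lambda^4$, then $f_s(n)\le\Lambda^5\sqrt{sn\log n}$.
\end{proposition}

As in~\cite{DR10,DRR,HRS}, we place random graphs on the lines of a finite plane. The new features are that these graphs come from $J$, and that each point of the plane is replaced by a large clique.

We may assume that $n\ge sD$, since otherwise the claimed bound exceeds $n$. Set $t=\lfloor s/2D\rfloor\ge s/4D$, and choose a prime $p$ with $n\le p^2t\le4n$, noting that $D\le p\le4\sqrt{nD/s}$. Fix $D$ directions in $\F_p^2$. By a \emph{line} we will mean one of the $Dp$ lines in these directions. Let $Q_1,\dots,Q_\chi$, where $\chi\le\Lambda$, be the cliques in Theorem~\ref{thm:block}$(b)$, and identify each of them with a subset of $[s]$.

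The vertex set of our graph $G$ is the union of disjoint \emph{fibres} $F_x$ of size $t$, one for each $x\in\F_p^2$. For each line $L$ and each $x\in L$, independently choose a uniform \emph{class} $c\in[\chi]$ and a uniform injection $F_x\to[s]$. If a vertex of $F_x$ is mapped to an element of $Q_c$, then that vertex of $J$ is its \emph{$L$-type}; otherwise it has no $L$-type. Each fibre is a clique of $G$. Two vertices in different fibres are adjacent if their fibres lie on a line $L$, and they have $L$-types that are adjacent in $J$.

\begin{lemma}
$G$ is $K_{s+1}$-free.
\end{lemma}

\begin{proof}
Let $K$ be a clique, and let $A\subset\F_p^2$ index the fibres that it meets. If $|A|=1$, then $|K|\le t$. If $|A|\ge2$ and $A$ lies in a line $L$, then the vertices of $K$ have distinct $L$-types which form a clique of $J$, so $|K|\le s$. Otherwise $A$ is a non-collinear set that determines at most $D\le p$ directions. In particular $|A|\le p$, since larger sets determine all $p+1$ directions. Sz\H{o}nyi~\cite{Sz} proved that, for $p$ prime, a non-collinear set of $a\le p$ points in $\F_p^2$ determines at least $(a+3)/2$ directions. Hence $|K|\le|A|t\le2Dt\le s$.
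\end{proof}

Call a line $L$ \emph{useful} for $T\subset\F_p^2$ if $|T\cap L|\ge|T|/2p$, and each class is chosen on $L$ by at least $|T\cap L|/2\chi$ points of $T\cap L$.

\begin{lemma}\label{lem:useful}
With positive probability, every $T\subset\F_p^2$ with $|T|\ge2\Lambda^2p$ satisfies $\sum_L|T\cap L|\ge D|T|/4$, where the sum is over the lines that are useful for $T$.
\end{lemma}

\begin{proof}
The lines with $|T\cap L|\ge|T|/2p\ge\Lambda^2$ account for at least half of the $D|T|$ incidences between $T$ and the lines. By Chernoff's inequality, each of them fails to be useful with probability at most $\chi e^{-|T\cap L|/8\chi}\le e^{-|T\cap L|/16\Lambda}$, independently. The conclusion therefore fails for $T$ with probability at most $2^{Dp}e^{-D|T|/64\Lambda}\le n^{-3|T|}$. Now take a union bound over $T$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Fix classes as in Lemma~\ref{lem:useful}, leaving the injections random. Call $S\subset V(G)$ \emph{even} if, for some $a\ge1$, it meets every fibre in either $0$ or $a$ vertices. Let $S$ be even with $|S|\ge2\Lambda^2sp$, and let $T$ index the fibres that it meets, so that $|T|=|S|/a\ge2\Lambda^2p$.

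Let $L$ be useful for $T$, and let $S_L$ be the part of $S$ in the fibres on $L$, so that $|S_L|\ge\Lambda^2s$. If $S_L$ is $K_s$-free, then by Theorem~\ref{thm:block}$(a)$ its $L$-types avoid some set $H\subset V(J)$ of size $h=\lceil s/\Lambda\rceil$. For a given $H$, the $a$ vertices in a fibre of class $c$ avoid $H$ with probability at most $e^{-a|H\cap Q_c|/s}$. Hence $S_L$ is $K_s$-free with probability at most
$$\binom{|V(J)|}{h}\exp\Big(-\frac{h|S_L|}{2\chi s}\Big)\le\Big(e\Lambda^2e^{-|S_L|/2\Lambda s}\Big)^h\le e^{-|S_L|/4\Lambda^2}.$$
Different lines are independent, so $S$ is $K_s$-free with probability at most $e^{-D|S|/16\Lambda^2}\le n^{-3|S|}$. By a union bound, we can choose $G$ so that every even set of size at least $2\Lambda^2sp$ contains a $K_s$.

Finally, if the largest even subset of a set $S$ has size $k$, then at most $k/a$ fibres meet $S$ in $a$ or more vertices, and so $|S|\le k(1+\log t)$. Every $K_s$-free set in $G$ therefore has size at most $2\Lambda^2sp(1+\log s)\le\Lambda^5\sqrt{sn\log n}$. Since $G$ has at least $n$ vertices, the proposition follows.
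\end{proof}

\section{The construction when $n$ is large}\label{sec:large}

\begin{proposition}\label{prop:large}
If $\log n\ge s/\Lambda^4$, then $f_s(n)\le\Lambda^5\sqrt{sn\log n}$.
\end{proposition}

Here we follow~\cite{MSV} in overlaying blow-ups of sparse random structures, an idea that goes back to Hefty, Horn, King and Pfender~\cite{HHKP}. We make two further changes besides using $J$. We overlay fifty structures instead of two, which allows each of them to have high girth. Also, instead of destroying all triangles that are not contained in a block, we destroy only those that use two special vertices of a block.

\subsection{The construction}

Set $j=50$ and $b=j^3+j$. Let $J_0$ be the graph given by Theorem~\ref{thm:block} for $s-b$, and let $N=|V(J_0)|\le\Lambda s$. Form $J^+$ from $J_0$ by adding $b$ \emph{apex} vertices, each adjacent to all other vertices. Define
$$n_0=\lceil n^{11/20}\rceil,\qquad m=\Big\lceil\Lambda^2\sqrt{n(\log n)/s}\,\Big\rceil,\qquad k=\lceil\Lambda^2s\rceil m,\qquad r=\frac{4n}{n_0},\qquad\ell=\frac{8n}{m}.$$
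By our assumption on $n$, each of $s$, $D$ and $N$ is $n^{o(1)}$, and each of $m$, $k$ and $\ell$ is $n^{1/2+o(1)}$. Moreover, $k/\ell\ge\Lambda^6(\log n)/8$ and $N\le\Lambda^5\log n$, so
\begin{equation}\label{eq:slack}
(D+N)\ell=o(k).
\end{equation}

Let $V$ be a set of size $2n$. For each \emph{colour} $c\in[j]$, take a set of $n_0$ \emph{points}, and $D$ \emph{layers}, each consisting of $m$ \emph{blocks}. Make all of the following choices independently. Let $\pi_c$ be a uniformly random map from $V$ to the points. Each point joins one uniformly random block in each layer, and receives a \emph{type} in that block, which with probability $1/2$ is a uniform apex vertex, and is otherwise a uniform vertex of $J_0$. We say that $x\in V$ lies in a block of colour $c$, with a given type, if $\pi_c(x)$ does.

Call a point \emph{bad} if it lies on a cycle of length at most $16$ in the incidence graph between the points and blocks of its colour. Let $\Gamma_c$ be this incidence graph with the bad points deleted. Two elements $x,y\in V$ are \emph{$c$-collinear} if $\pi_c(x)$ and $\pi_c(y)$ belong to $\Gamma_c$ and are at distance at most $2$ in it, and \emph{$c$-close} if they are at distance at most $4$. Distance zero is allowed.

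The vertices of $G$ are the $x\in V$ such that no $\pi_c(x)$ is bad. Two vertices $x$ and $y$ are joined by an edge of colour $c$ if
\begin{itemize}
\item $\pi_c(x)\ne\pi_c(y)$, and they lie in a common block of colour $c$ (necessarily unique), in which their types are adjacent in $J^+$;
\item they are not $c'$-collinear for any $c'\ne c$; and
\item if both of these types are apex vertices, then they are not $c'$-close for any $c'\ne c$.
\end{itemize}

\begin{lemma}
$G$ is $K_{s+1}$-free.
\end{lemma}

\begin{proof}
Suppose that $K$ is a clique of size $s+1$. Since no $\Gamma_c$ has a cycle of length $4$ or $6$, every monochromatic clique lies in a block of its colour. By Ramsey's theorem, there is thus a block, of colour $c$ say, whose intersection $K'$ with $K$ has size at least $j+1$. Any two vertices of $K'$ are $c$-collinear, so the edge between them has colour $c$. Hence their types are distinct and form a clique of $J^+$, and in particular $K'\ne K$.

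Let $A\subset K'$ be any set of size $j+1$, and let $v\in K\setminus K'$. At most one edge from $v$ to $A$ has colour $c$, since otherwise $v$ would lie in the block. So there are two vertices $x,y\in A$ that are joined to $v$ in the same colour $c'\ne c$. These two vertices are $c'$-close but not $c'$-collinear, and so, by the girth of $\Gamma_{c'}$, they determine $\pi_{c'}(v)$. Vertices with the same image under $\pi_{c'}$ are not adjacent, so the triple $(x,y,c')$ determines $v$. It follows that $|K\setminus K'|\le j^3$.

At most $s-b$ vertices of $K'$ have types in $J_0$, so at least $b+1-j^3=j+1$ have apex types. Taking $A$ to consist of such vertices, we find two of them that are $c'$-close for some $c'\ne c$. They are therefore not adjacent, which is a contradiction.
\end{proof}

\subsection{Every large set contains a tame set}

\begin{lemma}\label{lem:typical}
With probability $1-o(1)$, the following hold.
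\begin{itemize}
\item[$(a)$] Every point has at most $r$ preimages in $V$, and every block contains at most $\ell$ elements of~$V$.
\item[$(b)$] $G$ has at least $n$ vertices.
\item[$(c)$] Every $S\subset V$ of size $2jk$ satisfies $|\pi_c(S)|\ge2k$ for some colour $c$.
\end{itemize}
\end{lemma}

\begin{proof}
Chernoff's inequality gives the first part of~$(a)$, and shows that every block has at most $2n_0/m$ points, which gives the second. For $i\le8$, the expected number of $2i$-cycles in an incidence graph is at most $(n_0D/m)^i\le n^{2/5+o(1)}$. By Markov's inequality, we may thus assume that there are at most $n^{9/20}$ bad points, and then at most $rn^{9/20}\le n$ elements of $V$ are discarded. Finally, choosing $2k$ points of each colour and then $S$, we see that $(c)$ fails with probability at most
\[
n_0^{2jk}(2n)^{2jk}(2k/n_0)^{2j^2k}=\big(n^{31/20-5/2+o(1)}\big)^{2jk}=o(1).\qedhere
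\]
\end{proof}

Call a $k$-set $S\subset V$ \emph{$c$-tame} if $\pi_c$ is injective on $S$ and, in the colours other than $c$, each element of $S$ is close to at most $k/16b$ elements of $S$ in total, and collinear with at most $k/16(N+b)$ in total.

\begin{lemma}\label{lem:tame}
If the conclusions of Lemma~\ref{lem:typical} hold, then every set of $2jk$ vertices of $G$ has a $c$-tame subset for some colour $c$.
\end{lemma}

\begin{proof}
By~$(c)$, there is a subset $S$ of size $2k$ on which some $\pi_c$ is injective. Fix a colour $c'\ne c$. For $y\in S$, let $d(y)$ and $d'(y)$ count the elements of $S$ that are, respectively, $c'$-close to $y$ and $c'$-collinear with $y$. We claim that
\begin{equation}\label{eq:degrees}
\sum_{y\in S}d(y)^2\le2|S|^2D\ell\qquad\text{and}\qquad\sum_{y\in S}d'(y)\le3|S|\ell.
\end{equation}
Since $b$ and $j$ are constants, \eqref{eq:slack} and~\eqref{eq:degrees} imply that all but $o(k)$ elements of $S$ obey both bounds in the definition of tameness. The lemma therefore follows from the claim.

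For the first inequality, fix $x\in S$ and count the pairs $(y,z)\in S^2$ with $y$ close to both $x$ and $z$. The ball of radius $8$ around $\pi_{c'}(x)$ in $\Gamma_{c'}$ is a tree, which we root at its centre, and $\pi_{c'}(y)$ and $\pi_{c'}(z)$ are at distance at most $4$ in this tree. Whichever of these two points is nearer to the root (either one, if there is a tie) is within distance $2$ of the grandparent of the other, where we regard the root as its own grandparent. At most $D\ell$ vertices are mapped to within distance $2$ of a given point, so there are at most $2|S|D\ell$ pairs. Summing over $x$ gives the inequality.

For the second, note that $\sum_yd'(y)\le\sum_B|S_B|^2$, where $S_B$ is the part of $S$ in the block $B$ of colour $c'$, and that $|S_B\cap S_{B'}|\le r$ for $B\ne B'$. Call $B$ \emph{heavy} if $|S_B|\ge a:=2\sqrt{|S|r}$. For any $i\le a/r+1$ heavy blocks we have
$$|S|\ge\sum|S_B|-\binom i2r\ge\frac12\sum|S_B|\ge\frac{ia}2,$$
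and so $i\le a/2r$. Thus there are at most $a/r$ heavy blocks, and the sum of $|S_B|$ over all of them is at most $2|S|$. Hence $\sum_B|S_B|^2\le2|S|\ell+aD|S|\le3|S|\ell$, since $aD=n^{19/40+o(1)}\le\ell$.
\end{proof}

\subsection{Every tame set contains a copy of $K_s$}

A \emph{good copy} of colour $c$ is a set of $s$ elements of $V$ in a block of colour $c$ whose types form a clique of $J^+$, such that no two of them are collinear in another colour, and no two with apex types are close in another colour. A good copy contained in $V(G)$ is a clique of $G$.

\begin{lemma}\label{lem:good}
Condition on all of the maps $\pi_{c'}$, and on all choices in the colours other than $c$. A given $c$-tame set $S$ then contains a good copy of colour $c$ with probability at least $1-n^{-3k}$.
\end{lemma}

\begin{proof}
Consider one layer. Since $\pi_c$ is injective on $S$, the elements of $S$ independently choose a \emph{cell}, meaning a pair (block, type). Go through the first $\lfloor m/4\rfloor$ blocks in order, and in each block reveal the contents of the cells one at a time. At each step, call an element of $S$ \emph{eligible} if it is not in an earlier cell, it is not collinear in another colour with any element already selected in this block, and, in the case of an apex cell, it is not close in another colour to any element already selected from an apex cell of this block. If the current cell contains an eligible element, then select one.

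Say that the cell \emph{fails} if nothing is selected, although the earlier cells contain at most $k/2$ elements of $S$. When the latter holds, there are at least $k/4$ eligible elements, by tameness. Given the past, these lie in the current cell independently, each with probability at least $1/2mb$ for an apex cell, and at least $1/2mN$ for any other. The conditional probability of failure is thus at most $e^{-\Lambda^2s/8b}$ or $e^{-\Lambda/8}$, respectively.

Say that a block \emph{fails} if an apex cell fails, or at least $h=\lceil s/2\Lambda\rceil$ other cells fail. Given the earlier blocks, this has probability at most
$$be^{-\Lambda^2s/8b}+\binom Nhe^{-\Lambda h/8}\le e^{-s/25}.$$
If these $\lfloor m/4\rfloor$ blocks contain at most $k/2$ elements of $S$, and one of them does not fail, then the elements selected in that block include a good copy, by Theorem~\ref{thm:block}$(a)$. By Hoeffding's inequality, the layer therefore contains no good copy in $S$ with probability at most
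$$e^{-k/8}+e^{-s\lfloor m/4\rfloor/25}\le e^{-k/200\Lambda^2}.$$
The $D$ layers are independent, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
By Lemma~\ref{lem:good} and a union bound over at most $j(2n)^k$ pairs $(c,S)$, with probability $1-o(1)$ every tame set contains a good copy. By Lemmas~\ref{lem:typical} and~\ref{lem:tame}, there is thus an outcome in which $G$ has at least $n$ vertices, and every $2jk$ of them span a $K_s$. Since $G$ is $K_{s+1}$-free and $2jk\le\Lambda^5\sqrt{sn\log n}$, we are done.
\end{proof}

\section{Two lemmas that together imply the lower bound}\label{sec:two}

Let $G$ be a $K_{s+1}$-free graph with $n\ge s$ vertices, and set
$$\beta=\frac{(\log s)^6}{s}\qquad\text{and}\qquad\gamma=s^{12}.$$
For non-negative vertex weights $w$, write $w(A)=\sum_{v\in A}w_v$ and $w^A=\prod_{v\in A}w_v$. Let $M_G(w)$ and $T_G(w)$ be the sums of $w^A$ over the edges and over the triangles of $G$, respectively. A \emph{clique family} is a family $\cK$ of cliques of $G$, each with at least two vertices, and a set is \emph{$\cK$-free} if it contains no member of $\cK$. Define
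$$P(w)=\beta M_G(w)+\gamma\sum_{K\in\cK}w^K\qquad\text{and}\qquad\Phi_\cK(w)=\sum_vw_v(1-\log w_v)-P(w),$$
where $0\log0=0$. When $\cK=\emptyset$ and $\beta$ is replaced by $1$, this is the potential used in~\cite{OAI}, where it is credited to Davies.

Our first lemma says that, at the optimum of $\Phi_\emptyset$, the copies of $K_s$ have exponentially small weight compared with the edges.

\begin{lemma}\label{lem:static}
If $w$ maximises $\Phi_\emptyset$, then the sum of $w^K$ over the copies $K$ of $K_s$ in $G$ is at most $e^{-s}M_G(w)$.
\end{lemma}

When $n$ is large, a random set with these weights may still contain far more copies of $K_s$ than vertices, so we cannot simply delete a vertex from each. The second lemma deals with this.

\begin{lemma}\label{lem:rounding}
For every clique family $\cK$ and all weights $w$, there is a $\cK$-free set of size at least $\Phi_\cK(w)/(6\log n)$.
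\end{lemma}

The function $\Phi_\cK$ is continuous and tends to $-\infty$ as $\|w\|_\infty\to\infty$, so it has a maximum. The derivative of $t(1-\log t)$ is infinite at zero, so every maximiser has positive coordinates, and satisfies
\begin{equation}\label{eq:stationary}
\log(1/w_v)=\partial_vP(w)\qquad\text{for every vertex }v.
\end{equation}
In particular, $w_v\le1$.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}, assuming Lemmas~\ref{lem:static} and~\ref{lem:rounding}]
Set
$$k=\sqrt{n(\log n)/\beta}=\sqrt{sn\log n}\,/(\log s)^3.$$
We must find a $K_s$-free set of size $\Omega(k)$. Neighbourhoods are $K_s$-free, so we may assume that $\Delta(G)\le k$. If $k>n^{3/4}$, then $\log n=O(\log s)$, and so $k=O(\sqrt{sn})$. In this case, the $s-1$ largest classes of a proper $(\Delta(G)+1)$-colouring cover at least $\min\{n,(s-1)n/(k+1)\}=\Omega(k)$ vertices.

Suppose then that $k\le n^{3/4}$, and let $w$ maximise $\Phi_\emptyset$. Comparing with the constant weight $k/10n$ gives
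$$\Phi_\emptyset(w)\ge\frac k{10}\Big(\frac{\log n}4-\frac{\beta k^2}{20n}\Big)=\frac{k\log n}{50}.$$
By~\eqref{eq:stationary}, we also have $\Phi_\emptyset(w)=w(V(G))+\beta M_G(w)$. Let $\cK$ consist of the copies of $K_s$. Since $\gamma e^{-s}\le\beta/2$, Lemma~\ref{lem:static} gives $\Phi_\cK(w)\ge\Phi_\emptyset(w)/2$. By Lemma~\ref{lem:rounding}, there is a $K_s$-free set of size at least $k/600$.
\end{proof}

\section{Optimal weights carry few copies of $K_s$}\label{sec:optimal}

\subsection{The weighted triangle theorem}

For $x\ge1$, define $g_x(a)=a\big(x+\max\{0,\log(1/a)\}\big)$, with $g_x(0)=0$. This function is increasing in $a$. Call a finite graph $\Gamma$ with positive vertex weights $w$ \emph{$C$-sparse} if
$$\sum_{u\in A}\ \sum_{v\in B\cap N(u)}w_uw_v\le Cg_x(w(A))$$
whenever $x\ge1$ and $A,B\subset V(\Gamma)$ satisfy $w(A),w(B)\le e^x$. The sets $A$ and $B$ may intersect.

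\begin{theorem}[{\cite[Section~3]{OAI}}]\label{thm:OAI}
For every $C\ge1$ there is a constant $\tau(C)$ such that every $C$-sparse weighted graph satisfies $T_\Gamma(w)\le\tau(C)M_\Gamma(w)$.
\end{theorem}

We take $\tau(C)$ to be the least such constant, so that $\tau$ is non-decreasing. A scaling argument shows that it grows at most polynomially.

\begin{observation}\label{obs:scaling}
$\tau(C)=O(C^2)$.
\end{observation}

\begin{proof}
Suppose that $(\Gamma,w)$ is $C$-sparse. Applying the definition with $x+\log C$ in place of $x$ shows that $(\Gamma,w/C)$ is $(1+\log C)$-sparse. Hence $\tau(C)\le C\tau(1+\log C)$. For $C\ge20$ we have $(1+\log C)^2\le C$, so induction on $\lceil C\rceil$ gives $\tau(C)\le\tau(20)C^2$ for all $C\ge1$.
\end{proof}

\subsection{Optimal weights are sparse}

For a set $S$ of vertices, write $\partial_S=\prod_{v\in S}\partial_v$. The polynomial $P$ is multilinear with non-negative coefficients, and $\partial_SP=0$ unless $S$ is a clique. Call a pair $(\cK,w)$ \emph{stable} if $w$ maximises $\Phi_\cK$ and
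$$\partial_SP(w)\le2\gamma\qquad\text{whenever }|S|\ge2.$$
The second condition is automatic when $\cK=\emptyset$. Given a stable pair, set $\beta_{uv}=\partial_u\partial_vP(w)$. Thus $\beta\le\beta_{uv}\le2\gamma$ if $uv$ is an edge, and $\beta_{uv}=0$ otherwise.

Let $w^-$ be obtained from $w$ by setting the weights on a set $B$ to zero. Applying the inequality $1\ge i-\binom i2$ to each monomial of $P$ with $i\ge1$ variables in $B$, and using~\eqref{eq:stationary}, we obtain
\begin{equation}\label{eq:deletion}
\Phi_\cK(w^-)\ge\Phi_\cK(w)-w(B)-\sum_{\{u,v\}\subset B}\beta_{uv}w_uw_v.
\end{equation}
The next lemma extends the cross-mass estimate of~\cite[Section~2]{OAI} to clique families.

\begin{lemma}\label{lem:cross}
Let $(\cK,w)$ be stable. If $x\ge1$ and $w(B)\le e^x$, then every set $A$ satisfies
$$\sum_{u\in A}\sum_{v\in B}\beta_{uv}w_uw_v\le2s^4g_x(w(A)).$$
\end{lemma}

\begin{proof}
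Set $Z=8\gamma e^{2x}$, and let $A_0$ be the set of vertices $u$ with $\sum_{v\in B}\beta_{uv}w_v\ge s^4x$. We claim that $w(A_0)\le1/Z$. This will imply that the double sum is at most $s^4xw(A)+e^{-x}$, and the lemma then follows on replacing $x$ by $x+\max\{0,\log(1/w(A))\}$.

Suppose that $w(A_0)>1/Z$, and set $\eps=Z^{-s}$. As in~\cite{AEKS}, start from $A_0$ and, as long as some vertex of the current set is adjacent to more than an $\eps$ fraction of its weight, pass to the neighbourhood of that vertex in the set. Since $G$ is $K_{s+1}$-free, this happens at most $s$ times. We end with a set $A_1\subset A_0$ such that $w(A_1)\ge Z^{-s^2-1}$ and $w(N(u)\cap A_1)\le\eps w(A_1)$ for all $u\in A_1$.

Let $\delta_u=Zw_u/w(A_1)$ for $u\in A_1$, and $\delta_u=0$ otherwise. We compare $w^-+\delta$ with $w^-$. The sum of $\delta^S$ over all cliques with $|S|\ge2$ is at most $\sum_{i=2}^s\eps Z^i/i!\le1$, so stability gives
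$$P(w^-+\delta)-P(w^-)\le\sum_u\delta_u\,\partial_uP(w^-)+2\gamma.$$
By concavity and~\eqref{eq:stationary}, the term $t(1-\log t)$ at a vertex $u$ increases by at least
$$-\delta_u\log(w_u+\delta_u)\ge\delta_u\big(\partial_uP(w)-(s^2+3)\log Z\big).$$
Each monomial of $\partial_uP$ has at most $s$ variables, so for $u\in A_1$ we have
$$\partial_uP(w)-\partial_uP(w^-)\ge\frac1s\sum_{v\in B}\beta_{uv}w_v\ge s^3x\ge(s^2+3)\log Z+1.$$
Combining these estimates with~\eqref{eq:deletion}, we get
$$\Phi_\cK(w^-+\delta)-\Phi_\cK(w)\ge Z-2\gamma-e^x-\gamma e^{2x}>0,$$
which contradicts the maximality of $w$.
\end{proof}

\subsection{Counting cliques}

For the rest of this section, let $w$ maximise $\Phi_\emptyset$, and set
$$L=(\log s)^2\qquad\text{and}\qquad a_0=s/\sqrt{\log s}.$$
We first show that no set of weight at least $a_0$ is almost complete. The exchange argument in the proof is that of Erd\H{o}s and Szemer\'edi~\cite{ES}.

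\begin{lemma}\label{lem:notcomplete}
Every set $A$ with $w(A)\ge a_0$ contains a vertex $v$ with $w(N(v)\cap A)\le(1-L/s)w(A)$.
\end{lemma}

\begin{proof}
Suppose not, and let $a=w(A)$. Let $Q$ be a largest clique in $A$, and regard each vertex as a non-neighbour of itself. A $w$-random vertex of $A$ has on average at most $|Q|L/s\le L$ non-neighbours in $Q$, so at least half of the weight of $A$ is on vertices with at most $2L$ of them. Hence there are sets $Q_0\subset Q$ and $B\subset A$, with $|Q_0|\le2L$ and $w(B)\ge as^{-3L}$, such that the set of non-neighbours in $Q$ of each vertex of $B$ is exactly $Q_0$. Any clique in $B$ can be added to $Q\setminus Q_0$, so the clique number of $G[B]$ is at most $2L$. By the Motzkin--Straus theorem~\cite{MS}, it follows that $2M_{G[B]}(w)\le(1-1/2L)w(B)^2$.

Define $w'$ by multiplying the weights on $B$ by $a/w(B)$, setting those on $A\setminus B$ to zero, and leaving the others unchanged. Expanding the quadratic form $M_G$ and using~\eqref{eq:stationary}, we get
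$$0\le\Phi_\emptyset(w)-\Phi_\emptyset(w')=a\log\frac a{w(B)}+\beta M_G(w'-w).$$
Every vertex of $B$ is adjacent to more than a $1-L/s$ fraction of the weight of $A$, and so
$$2M_G(w'-w)\le a^2\Big(1-\frac1{2L}\Big)+a^2-2a^2\Big(1-\frac Ls\Big)\le-\frac{a^2}{4L}.$$
Thus $a\le24L^2(\log s)/\beta=24s/\log s<a_0$, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:KW}
If $w(A)\le s^{11}$, then the sum of $w^K$ over the copies $K$ of $K_{s-2}$ in $A$ is at most $e^{-s}$.
\end{lemma}

\begin{proof}
We use the algorithm of Kleitman and Winston~\cite{KW}. Given $K$, start with $S=\emptyset$ and $A'=A$. While $w(A')\ge a_0$, let $v$ be the first vertex of $A'$, in a fixed order, that satisfies Lemma~\ref{lem:notcomplete} for $A'$. If $v\notin K$, remove it from $A'$. If $v\in K$, add it to $S$ and replace $A'$ by $A'\cap N(v)$.

At the end, the set $A'$ is determined by $S$, it contains $K\setminus S$, and its weight is less than $a_0$. Each addition to $S$ multiplies $w(A')$ by at most $1-L/s$, so $|S|\le1+11s/\log s$. The sum of $w^S$ over all possible $S$ is therefore at most $e^{O(s)}$. For each $S$ we have $i=|K\setminus S|\ge s/2$, so the sum of $w^{K\setminus S}$ over the corresponding $K$ is at most $a_0^i/i!\le(2e/\sqrt{\log s})^{s/2}$. The product of these two bounds is at most $e^{-s}$.
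\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
By Lemma~\ref{lem:cross}, and since $\beta\ge1/s$, every spanning subgraph $G'$ of $G$ is $2s^5$-sparse. So $T_{G'}(w)=O(s^{10})M_{G'}(w)$, by Observation~\ref{obs:scaling}. It follows by averaging that if $G'$ has an edge, then it has an edge whose ends have a common neighbourhood in $G'$ of weight at most $s^{11}$. Starting from $G$, delete such edges one at a time, and let $A_e$ be the common neighbourhood of the ends of $e$ at the moment when $e$ is deleted. Every copy of $K_s$ consists of its first deleted edge $e$ together with a copy of $K_{s-2}$ in $A_e$. Now apply Lemma~\ref{lem:KW} to each $A_e$, and sum over $e$.
\end{proof}

\section{From weights to sets}\label{sec:rounding}

We prove Lemma~\ref{lem:rounding} by choosing vertices one at a time, as in~\cite{OAI}. Choosing $v$ shortens each member of $\cK$ that contains $v$, and forbids every vertex $u$ with $\{u,v\}\in\cK$. The next lemma bounds the cost of removing the forbidden vertices.

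For a stable pair $(\cK,w)$, let $H$ be the graph formed by the two-element members of $\cK$, and define
$$\cE=\sum_vw_v\,\partial_vP(w)\qquad\text{and}\qquad\Delta_v=\sum_{\{u,u'\}\subset N_H(v)}\beta_{uu'}w_uw_{u'}.$$

\begin{lemma}\label{lem:cost}
$\sum_vw_v\Delta_v\le\cE$.
\end{lemma}

\begin{proof}
For $0<\theta\le2\gamma$, let $G_\theta$ be the graph of pairs $uu'$ with $\beta_{uu'}\ge\theta$, and set
$$T_\theta=\sum_vw_v\,M_{G_\theta[N_H(v)]}(w),\qquad\text{so that}\qquad\sum_vw_v\Delta_v=\int_0^{2\gamma}T_\theta\,d\theta.$$
Note that $T_\theta=T_\beta$ for $\theta\le\beta$. Fix $\theta\in[\beta,2\gamma]$, and define a weighted graph $(\Gamma,w')$ on two copies $V_1,V_2$ of $V(G)$ as follows. The weights are $\gamma w$ on $V_1$ and $\theta w$ on $V_2$. Join $v\in V_1$ to $u\in V_2$ if $uv\in E(H)$, and place a copy of $G_\theta$ on $V_2$.

We claim that $\Gamma$ is $s^5$-sparse. Let $w'(A),w'(B)\le e^x$. Suppose first that each of $A$ and $B$ lies in a single copy, and let $\lambda\in\{\gamma,\theta\}$ be the factor by which the weights on $A$ are scaled. Since $\beta_{uv}\ge\gamma$ on $H$ and $\beta_{uv}\ge\theta$ on $G_\theta$, each edge $uv$ of $\Gamma$ satisfies $w'_uw'_v\le\theta\beta_{uv}w_uw_v\le2\lambda\beta_{uv}w_uw_v$. Also $w(B)\le se^x$. By Lemma~\ref{lem:cross}, the weight of the edges from $A$ to $B$ is thus at most
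$$4s^4\lambda\,g_{x+\log s}(w(A))\le4s^4\big(1+\log(2\gamma s)\big)\,g_x(w'(A)).$$
The claim follows on splitting general sets $A$ and $B$ between the two copies.

Comparing coefficients gives $2\gamma M_H(w)\le\cE$ and $\theta M_{G_\theta}(w)\le\sum_{\{u,v\}}\beta_{uv}w_uw_v\le s\cE$. Hence
$$M_\Gamma(w')=2\gamma\theta M_H(w)+\theta^2M_{G_\theta}(w)\le2s\theta\cE.$$
On the other hand, $T_\Gamma(w')\ge\gamma\theta^2T_\theta$. By Observation~\ref{obs:scaling}, it follows that $T_\theta=O\big(s^{11}\cE/\gamma\theta\big)$. Integrating, we obtain $\sum_vw_v\Delta_v=O\big(s^{11}(\log s)/\gamma\big)\cdot\cE\le\cE$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rounding}]
Keeping $n$ fixed, we prove the lemma for all $K_{s+1}$-free graphs with at most $n$ vertices, by induction on the number of vertices. It is trivial when there are none.

Say that a clique family $\cK'$ \emph{covers} $\cK$ if every member of $\cK$ contains a member of $\cK'$. In this case every $\cK'$-free set is $\cK$-free. We may therefore replace $(\cK,w)$ by a pair $(\cK',w')$ that maximises $\Phi_{\cK'}(w')$ over all covers and all weights. The new pair, which we again call $(\cK,w)$, is stable. Indeed, if a clique $S$ with $|S|\ge2$ satisfied
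$$\sum_{K\in\cK,\ K\supset S}w^{K\setminus S}>1,$$
then replacing all of the members that contain $S$ by $S$ itself would increase $\Phi_\cK(w)$. So $\partial_SP(w)\le\gamma+\beta\le2\gamma$ for every such $S$.

Let $W$ be the total weight. By~\eqref{eq:stationary} and Jensen's inequality, $\cE\le W\log(n/W)$. If $W<1$, then $\Phi_\cK(w)\le W+\cE\le1+\log n$, and a single vertex suffices. So assume that $W\ge1$.

For a vertex $v$, let $B=\{v\}\cup N_H(v)$, and let $\cK_v$ consist of those sets $K\setminus\{v\}$, with $K\in\cK$, that are disjoint from $B$. By the definition of $H$, this is a clique family in $G-B$. Adding $v$ to a $\cK_v$-free subset of $V(G)\setminus B$ produces a $\cK$-free set. With $w^-$ as in~\eqref{eq:deletion}, the shortened members of $\cK$ contribute at most $\partial_vP(w)$ to the new polynomial, so
$$\Phi_{\cK_v}(w^-)\ge\Phi_\cK(w^-)-\partial_vP(w).$$
Since $w_v\le1$, $\gamma\,w(N_H(v))\le\partial_vP(w)$ and $\beta_{uv}\le2\gamma$, it now follows from~\eqref{eq:deletion} that
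$$\Phi_\cK(w)-\Phi_{\cK_v}(w^-)\le1+4\,\partial_vP(w)+\Delta_v.$$
Choose $v$ with probability $w_v/W$. By Lemma~\ref{lem:cost}, the expectation of the right-hand side is at most $1+5\cE/W\le6\log n$. Fix a vertex for which it is at most $6\log n$, and apply the induction hypothesis to $G-B$ and $\cK_v$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Vertex Folkman numbers and the remaining gap}\label{sec:final}

\begin{proof}[Proof of Corollary~\ref{cor:folkman}]
If $f_s(n)<n/r$, then $F(r,s)\le n$, since some colour class has at least $n/r$ vertices. By Theorem~\ref{thm:main}, this holds for some $n\le e^{O((\log s)^{4/5})}sr^2\log r$.

For the lower bound, let $G$ be a $K_{s+1}$-free graph with $n\ge s$ vertices, and set
$$\psi(x)=(\log s)^3\sqrt{x/(s\log x)},$$
which is bounded away from zero for $x\ge s$. Repeatedly give a new colour to a largest $K_s$-free set of uncoloured vertices. By Theorem~\ref{thm:main}, if $x\ge s$ vertices are uncoloured, then after $O(\psi(x))$ more steps at most $\max\{x/2,s-1\}$ remain. Summing a geometric series, we colour $G$ with $O(\psi(n))$ colours and no monochromatic $K_s$. Hence $n=F(r,s)$ satisfies $r=O(\psi(n))$. Since also $n\ge r$, the claimed bound follows.
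\end{proof}

\subsection{The remaining factor of $s^{o(1)}$}

Theorem~\ref{thm:main} does not determine $f_s(n)$ up to an absolute constant, and we do not know whether $f_s(n)=\Theta(\sqrt{sn\log n})$, with constants independent of $s$, when $n$ is large in terms of $s$. The loss in the upper bound is a fixed power of the loss in Theorem~\ref{thm:block}. A building block with no loss at all would have $O(s)$ vertices, and would need $\Omega(s)$ of them to hit all of its maximum cliques. It would therefore disprove the conjecture of Bollob\'as, Erd\H{o}s and Tuza, which Theorem~\ref{thm:block} does not settle.

\end{document}
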